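\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[letterpaper, margin = 1 in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Absence of Self-Trapping for a Quantum Particle in an Ohmic Bath}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Brownian motion in $\R^d$ with a bounded, translation-invariant self-interaction that decays as the inverse square of the time separation. This is the path measure of a quantum particle in an Ohmic bath, and the borderline case left open by the known central limit theorems for polarons. We prove that the motion is at least diffusive for every value of the coupling constant, provided the momentum transfers are dominated by a measure with finite mass and second moment. For the corresponding Hamiltonians we give a sharp condition for the existence of a ground state at zero total momentum, and under this condition we prove an invariance principle with finite effective mass. For a charge on a ring of radius $R$ in a dirty metal, we show that the Aharonov-Bohm oscillations of the ground state energy have amplitude of exact order $R^{-2}$ at every coupling. This decides between conflicting predictions on zero-temperature dephasing in that model.
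\end{abstract}

\section{Introduction}

This article concerns the large-time behavior of $d$-dimensional Brownian paths $X$ weighted by $\exp(\cA_T)$, where
\begin{equation}\label{action}
\cA_T=\int_0^T\!\!\!\int_0^t W(X_t-X_s,t-s)\,ds\,dt ,
\end{equation}
and where, typically, $W(x,t)\sim\alpha F(x)/t^2$ for large $t$, with $F$ bounded. Such actions arise on integrating out a bath whose spectral density is linear at low frequencies, a so-called Ohmic bath. The basic example is the bath of particle-hole pairs in a metal \cite{SG,RK}. The diffusion constant of the weighted path is the inverse of the effective mass of the particle, and the question is whether strong coupling can make it vanish. We show that it cannot.

Spohn \cite{Sp} argued that a sufficiently long memory should trap the particle at large coupling. For short memory, central limit theorems were proved by Betz and Spohn \cite{BS}, Gubinelli \cite{Gub}, Mukherjee and Varadhan \cite{MV}, and Betz and Polzer \cite{BP}. Mukherjee \cite{Muk} treats all couplings under the condition $|W(x,t)|\le C(1+t)^{-\gamma}$ with $\gamma>2$. He expects this range to be sharp, with no central limit theorem for $1<\gamma\le2$, in view of a phase transition found by Osada and Spohn \cite{OS} for those exponents. More recently, Betz, Schmidt and Sellke \cite{BSS} obtained subdiffusive bounds for certain long-range attractive potentials. Polzer \cite{Pol} showed, for a class of polaron models, that the overlap of the ground state with the vacuum is a lower bound for the diffusion constant.

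At $\gamma=2$ the interaction between past and future is no longer bounded. For a particle held fixed it diverges logarithmically, and the overlap with the vacuum is zero. This is Anderson's orthogonality catastrophe \cite{And}. We prove that the endpoint $\gamma=2$ nevertheless belongs to the diffusive side, for all $\alpha$ and in all dimensions, and that the recoil of a mobile particle restores a positive overlap. For isotropic $F$ with $F(0)=1$ and power decay, the effective mass is at most $\exp[(\pi^2/d+o(1))\alpha]$ as $\alpha\to\infty$, whatever the shape of $F$.

The same question has been debated in mesoscopic physics. The ground state energy of a free charge on a ring of radius $R$ oscillates with the enclosed magnetic flux, with amplitude of order $R^{-2}$. Guinea \cite{Gui} coupled the charge to a disordered electron gas, which leads to \eqref{action} with
\begin{equation}\label{FR}
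F(x)=F_R(x)=\left(1+4R^2\sin^2(x/2R)\right)^{-1/2}.
\end{equation}
His renormalization group analysis gave a faster decay in $R$. So did the simulations of Golubev, Herrero and Zaikin \cite{GHZ}, who interpreted the effect as dephasing at zero temperature. Variational calculations by Horovitz and Le Doussal \cite{HL}, and simulations by Kagalovsky and Horovitz \cite{KH}, gave $R^{-2}$ instead. We prove the $R^{-2}$ law for every coupling and every flux.

The argument has two parts. First, we differentiate the action twice along a deterministic shift of the path. Bounding the second derivative by its supremum gives the Mermin-Wagner estimate for inverse-square interactions \cite{Sim,Pf}, which shows only logarithmic spreading. We take its conditional expectation instead. This involves the characteristic function of the increments, and so it is small once the path has begun to spread. Second, we bound that characteristic function in terms of the cost of a shift. The two estimates together bound a single $L^2$ norm by a small multiple of itself plus a constant. Conditioning a derivative of a retarded action and then absorbing the result is a device used by Bley and Thomas \cite{BT} for exponential moments. To separate different time intervals we use a Poisson expansion of the kind introduced for the polaron in \cite{MV}, applied only to a bounded part of the action. No correlation inequality is needed, and the diffusive lower bound holds for interactions of either sign.

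Section 2 states the theorems and section 3 applies them to three models. Section 4.1 contains the main estimates, 4.2 deduces the theorems, and 4.3 comments on their scope. Two operator-theoretic arguments are given in the appendix.

\section{Theorems}

Throughout, $d\ge1$, and $\mu$ is a measure on $\R^d\setminus\{0\}$ with
\begin{equation}
\mu(\R^d\setminus\{0\})\le1,\qquad b\equiv\int|k|^2\,\mu(dk)<\infty .
\end{equation}
We call a family of such measures \emph{uniform} if $b$ is bounded on it and $\mu(|k|<u)\to0$ as $u\to0$, uniformly on it. A family with one member is uniform. The pair potential has the form
\begin{equation}\label{W}
W(x,t)=\int\cos(k\cdot x)\,w(k,t)\,\mu(dk),\qquad |w(k,t)|\le\frac{\alpha}{t^2},
\end{equation}
with $w$ real, measurable and bounded. Since $\alpha$ is only an upper bound, we take $\alpha\ge1$. With $E$ the expectation for standard Brownian motion starting at $0$, we set
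\[
Z_T=E\left[e^{\cA_T}\right],\qquad E_T[Y]=Z_T^{-1}E\left[Ye^{\cA_T}\right].
\]
All four theorems involve the same finite constant $A=A(\alpha,\mu)$. It does not depend on $w$, and in particular not on the short-time cutoff $\sup|w|$.

\begin{theorem}\label{T1}
For $0\le s<t\le T$, $k\ne0$, and every unit vector $\nu$,
\begin{equation}\label{main}
\left|E_T\left[e^{ik\cdot(X_t-X_s)}\right]\right|\le\frac{A}{|k|^2(t-s)},\qquad
E_T\left[(\nu\cdot(X_t-X_s))^2\right]\ge\frac{t-s}{2A}.
\end{equation}
For fixed $\alpha$, a single $A$ may be used for all $\mu$ in a uniform family.
\end{theorem}

The next two theorems concern potentials that come from a Bose field. A \emph{bath} is a measure $\varrho(dk,d\omega)$ on $(\R^d\setminus\{0\})\times(0,\infty)$, even in $k$, such that
\begin{equation}\label{bath}
\int_{\omega>0}e^{-\omega t}\varrho(dk,d\omega)=w(k,t)\,\mu(dk),\qquad t>0,
\end{equation}
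with $w$ as in \eqref{W}. On the symmetric Fock space over $L^2(\varrho)$, with vacuum $\Omega$, the Hamiltonian at total momentum $P$ is
\begin{equation}
H(P)=\tfrac12(P-P_f)^2+H_f-a(1)-a^\dagger(1).
\end{equation}
Here $P_f$ and $H_f$ are the second quantizations of $k$ and $\omega$, and $1$ is the constant function. By \eqref{bath}, $\int(1+\omega^{-1})\,d\varrho<\infty$, so $H(P)$ is self-adjoint and bounded below on $D(P_f^2)\cap D(H_f)$. We write $\cE(P)=\inf\operatorname{spec}H(P)$.

\begin{theorem}\label{T2}
Let $W$ come from a bath, and suppose that
\begin{equation}\label{log}
\int_{|k|<1}\ln(1/|k|)\,\mu(dk)<\infty .
\end{equation}
Then $H(0)$ has a ground state $\psi$, unique up to a phase, and $(\Omega,\psi)\ne0$. As $T\to\infty$, the law of $(T^{-1/2}X_{Tt})_{0\le t\le1}$ under $E_T$ converges weakly on $C([0,1],\R^d)$ to that of a Brownian motion whose covariance matrix $D$ satisfies
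\[
(2A)^{-1}\le D\le1 .
\]
Conversely, if \eqref{log} fails and $t^2w(k,t)$ is bounded below by a positive constant for $t\ge1$, then $H(0)$ has no ground state.
\end{theorem}

We call $D^{-1}$ the effective mass. Now let $d=1$ and let $\mu$ be supported in $R^{-1}\Z$, so that the particle may be placed on a ring of radius $R$. If the ring encloses $\Phi$ flux quanta, its Hamiltonian is the direct sum of the operators $H((n-\Phi)/R)$, $n\in\Z$. The ground state energy is then $\cE_R(\Phi)=\inf_n\cE((n-\Phi)/R)$, which has period $1$ in $\Phi$.

\begin{theorem}\label{T3}
For a bath on a ring of radius $R$, and $|\Phi|\le1/2$,
\begin{equation}\label{ring}
\frac{\Phi^2}{2AR^2}\le\cE_R(\Phi)-\cE_R(0)\le\frac{\Phi^2}{2R^2}.
\end{equation}
\end{theorem}

\begin{theorem}\label{T4}
Fix $\mu$ with $\mu(|k|<u)=O(u^\sigma)$ for some $\sigma>0$. Let $d_*=d$ if $\mu$ is rotation invariant, and $d_*=1$ otherwise. Then $A$ may be chosen so that
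\begin{equation}
\limsup_{\alpha\to\infty}\frac{\ln A(\alpha,\mu)}{\alpha}\le\frac{\pi^2}{d_*}.
\end{equation}
\end{theorem}

\section{Applications}

\subsection{The inverse-square polaron}
Let $F$ be a real, positive definite, $C^2$ function with $F(0)=1$ and $|F(x)|\le C|x|^{-\sigma}$ for some $0<\sigma<d$. Examples are $e^{-|x|^2}$ and $(1+|x|^2)^{-1/2}$. By Bochner's theorem, $F$ is the Fourier transform of a probability measure $\mu$ with $b=-\Delta F(0)$. With $N$ a standard Gaussian vector,
\[
\mu(|k|<u)\le e^{1/2}\int e^{-|k|^2/2u^2}\mu(dk)=e^{1/2}E[F(N/u)]=O(u^\sigma),
\]
so $\mu$ has no atom at $0$ and \eqref{log} holds. For $\tau>0$, the bath $\varrho=\alpha\,\omega e^{-\tau\omega}d\omega\,\mu(dk)$ gives
\begin{equation}\label{model}
W(x,t)=\frac{\alpha F(x)}{(t+\tau)^2}.
\end{equation}
By Theorem \ref{T2}, this model has a ground state and obeys a non-degenerate invariance principle for every $\alpha$. If $F$ is radial, Theorem \ref{T4} bounds the effective mass by $\exp[(\pi^2/d+o(1))\alpha]$, uniformly in $\tau$. Note that $\int\omega^{-2}d\varrho=\infty$, so the same bath has no ground state when coupled to an immobile particle.

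\subsection{A heavy particle in an electron gas}
Let the particle interact through a real Schwartz potential $V$ with a three-dimensional Fermi sea. The standard effective action \cite{SG,RK} treats the particle-hole pairs as bosons. It corresponds to $\varrho=|\hat V(k)|^2S(k,\omega)\,dk\,d\omega$, where, up to a constant factor,
\[
S(k,\omega)=\int_{|p|<k_F<|p+k|}\delta\left(\omega-p\cdot k-|k|^2/2\right)dp .
\]
The delta function restricts $p$ to a plane, which meets the shell $k_F^2-2\omega<|p|^2<k_F^2$ in a set of area at most $2\pi\omega$. Hence $S\le2\pi\omega/|k|$, and clearly $\int S\,d\omega\le4\pi k_F^3/3$. Conditions \eqref{W} and \eqref{log} therefore hold with $\mu$ proportional to $(1+|k|^{-1})|\hat V(k)|^2dk$. A change of the bare mass amounts to a rescaling of lengths. Thus in this model the effective mass is finite and the quasi-particle weight $|(\Omega,\psi)|^2$ is positive, for every $V$ and every finite bare mass. This confirms the three-dimensional prediction of Rosch and Kopp \cite{RK}.

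\subsection{A ring in a dirty metal}
Guinea's model is \eqref{model} with $d=1$ and $F=F_R$ from \eqref{FR}, lengths being measured in units of the mean free path. The kernel $F_R(x-y)$ is the restriction to a circle of radius $R$ of the positive definite kernel $(1+|x-y|^2)^{-1/2}$ on $\R^3$. So $F_R$ is the Fourier transform of a probability measure on $R^{-1}\Z$, with second moment $-F_R''(0)=1$. We discard the atom at $0$, which shifts all energies by the same amount, and call the rest $\mu_R$.

The family $\{\mu_R\}_{R>0}$ is uniform. Otherwise $\mu_{R_n}(|k|<u_n)\ge c>0$ with $u_n\to0$, which forces $R_n\to\infty$. The Fourier measures of $F_{R_n}$ then converge weakly to that of $(1+x^2)^{-1/2}$. The latter would have an atom at $0$, contrary to section 3.1.

It follows that \eqref{ring} holds with a constant $A$ that depends on $\alpha$ alone. The amplitude of the oscillations lies between $1/(8AR^2)$ and $1/(8R^2)$, for all $R$ and all cutoffs $\tau$. This excludes both an anomalous power of $R$ and exponential suppression beyond a dephasing length.

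\section{Proof of the theorems}

In sections 4.1 and 4.2, $C,C_0,C_1$ are absolute constants. We put $J_L=(-L,L)$, $\theta=(4\sqrt\alpha)^{-1}$, and $\bar f(\ell)=\ell^{-1}\int_0^\ell f$. Hardy's inequality gives
\begin{equation}\label{hardy}
\|\bar f(a\,\cdot)\|_{L^2(0,\Lambda)}\le2a^{-1/2}\|f\|_{L^2(0,\Lambda)},\qquad 0<a\le1 .
\end{equation}

An action on continuous paths $X:\R\to\R^d$ is \emph{admissible} if it has the form
\begin{equation}
\cA=\iint_{s<t}\int c(s,t,k)\cos\left(k\cdot(X_t-X_s)\right)\mu(dk)\,ds\,dt,\qquad|c(s,t,k)|\le\frac{\alpha}{(t-s)^2},
\end{equation}
where $c$ is real, measurable, bounded, and zero for $(s,t)$ outside a bounded set. This class contains $\cA_T$ and is invariant under time translations. Two sets of times are \emph{decoupled} if $c=0$ on all pairs with one time in each.

Let $B$ be a finite union of bounded open intervals and $y$ a continuous path. We denote by $\la\cdot\ra_B$ the expectation under which $X=y$ off $B$, while on $B$ the path consists of independent Brownian bridges, weighted by $e^{\cA}$ and normalized. For $B'\subset B$, conditioning $\la\cdot\ra_B$ on the path off $B'$ gives $\la\cdot\ra_{B'}$. If $B$ consists of two decoupled intervals, the two pieces of the path are independent.

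The central quantity is
\begin{equation}
\phi(L,k)=\sup\left|\la e^{ik\cdot X_0}\ra_{J_L}\right|,
\end{equation}
where the supremum runs over all admissible actions and all boundary paths $y$. It is at most $1$, even in $k$, and, by conditioning, non-increasing in $L$. As a supremum of continuous functions it is measurable. We write $\bar\phi$ for its average in the first variable, and define
\begin{equation}\label{M}
M(\Lambda)=1+15\alpha\int|k|^2\int_0^\Lambda\bar\phi(\theta r,k)^2\,dr\,\mu(dk).
\end{equation}
This is finite for each $\Lambda$. The main task is to bound it independently of $\Lambda$.

\subsection{Principal lemmas}

Let $\cA'$ be obtained from an admissible $\cA$ by setting $c=0$ on a Borel set $\Gamma$ of pairs $s<t$. Then $\cA'$ is admissible. We call $\eps=\alpha\iint_\Gamma(t-s)^{-2}ds\,dt$ the \emph{cost} of the removal, and assume it to be finite. Let $\xi$ be a Poisson process on $\Gamma$ with intensity $\alpha(t-s)^{-2}ds\,dt$, with probability $\mathbf P$ and expectation $\mathbf E$.

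\begin{lemma}[Removal Lemma]
Let $\la\cdot\ra$ and $\la\cdot\ra'$ be the expectations obtained by weighting the same probability measure with $e^{\cA}$ and with $e^{\cA'}$. There are functionals $G_\xi$, depending only on the increments $X_t-X_s$ with $(s,t)\in\xi$, such that $|G_\xi|\le1$, $G_\emptyset=1$, and for $|Y|\le1$,
\begin{equation}\label{rem1}
|\la Y\ra|\le e^{2\eps}\,\mathbf E\left|\la YG_\xi\ra'\right|.
\end{equation}
If $\eps\le1$, then also
\begin{equation}\label{rem2}
|\la Y\ra-\la Y\ra'|\le7\eps .
\end{equation}
\end{lemma}
\begin{proof}
Let $G_\xi$ be the product over $(s,t)\in\xi$ of
\[
\alpha^{-1}(t-s)^2\int c(s,t,k)\cos\left(k\cdot(X_t-X_s)\right)\mu(dk).
\]
Each factor has modulus at most $1$. With $U=\cA-\cA'$, the exponential formula for Poisson processes gives $e^U=e^\eps\,\mathbf EG_\xi$. Since $\la Y\ra=\la Ye^U\ra'/\la e^U\ra'$ and $|U|\le\eps$, we obtain \eqref{rem1}. The density $e^U/\la e^U\ra'$ differs from $1$ by at most $e^{2\eps}-1$, which gives \eqref{rem2}.
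\end{proof}

One removal will occur repeatedly. Suppose that we decouple $J_\ell$ from the complement $J_{\ell'}^c$, where $\ell\le\ell'/2$. Each pair of $\xi$ has an inner endpoint $u\in J_\ell$, and $\int_{|v|\ge\ell'}(u-v)^{-2}dv\le4/\ell'$. Therefore
\begin{equation}\label{nested}
\text{the distances $|u|$ have intensity at most $8\alpha/\ell'$ on $(0,\ell)$, and }\ \eps\le8\alpha\ell/\ell' .
\end{equation}

\begin{lemma}[Two-Point Lemma]
Let $r=t-s>0$ and $0<\ell\le\theta r$. If $B$ contains $s+J_\ell$ and $t+J_\ell$, then for every admissible action and boundary path,
\begin{equation}\label{two}
\left|\la e^{ik\cdot(X_t-X_s)}\ra_B\right|\le\min\left\{15\,\bar\phi(\ell,k)^2,\ \phi(\ell,k)^2+112\,\alpha\ell^2/r^2\right\}.
\end{equation}
\end{lemma}
\begin{proof}
Decouple $s+J_\ell$ from $t+J_\ell$. These intervals are at least $r/2$ apart, so the intensity of $\xi$ is at most $4\alpha/r^2\le1/(4\ell^2)$, and $\eps\le16\alpha\ell^2/r^2\le1$. After the removal the two pieces of the path are conditionally independent, and \eqref{rem2} gives the second bound.

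For the first, let $\rho_1$ and $\rho_2$ be the distances from $s$ and from $t$ to the nearest endpoint of a pair in $\xi$, both taken to be $\ell$ if $\xi$ is empty. Then $G_\xi$ depends only on the path off $(s+J_{\rho_1})\cup(t+J_{\rho_2})$. Conditioning on that part of the path, we get from \eqref{rem1} the upper bound $e^2\,\mathbf E[\phi(\rho_1,k)\phi(\rho_2,k)]$.

For $x_1,x_2<\ell$ we have $\mathbf P(\rho_i\le x_i)\le x_i/\ell$. The two events occur together either through a single pair or through two distinct pairs, and each alternative has probability at most $x_1x_2/\ell^2$. Hence, for all $x_1,x_2>0$,
\[
\mathbf P(\rho_1\le x_1,\ \rho_2\le x_2)\le2\min(x_1/\ell,1)\min(x_2/\ell,1).
\]
Writing the non-increasing function $\phi(\cdot,k)$ as an integral of the indicators of its level sets, we conclude that $\mathbf E[\phi(\rho_1,k)\phi(\rho_2,k)]\le2\bar\phi(\ell,k)^2$. Finally, $2e^2<15$.
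\end{proof}

Next we shift the path. Let $h$ be a real, continuous, piecewise smooth function vanishing off $J_L$, let $\nu$ be a unit vector, and write $\la\cdot\ra=\la\cdot\ra_{J_L}$. Define
\begin{equation}\label{I}
I=\int h'(t)^2\,dt+\iint_{s<t}(h(t)-h(s))^2\int c(s,t,k)\,(k\cdot\nu)^2\left\la\cos\left(k\cdot(X_t-X_s)\right)\right\ra\mu(dk)\,ds\,dt .
\end{equation}

\begin{lemma}[Shift Lemma]
The number $I$ is non-negative, and the following hold.
\begin{enumerate}
\item[(a)] If $|Y|\le1$, then $|\la Y(X+\lambda h\nu)\ra-\la Y\ra|\le|\lambda|\sqrt I$.
\item[(b)] If $\nu=k/|k|$ and $h(0)=1$, then $|\la e^{ik\cdot X_0}\ra|^2\le I/(I+|k|^2)$. Suppose in addition that $\ell<\ell'$, that $h=1$ on $J_{\ell'}$, and that $J_\ell$ is decoupled from $J_{\ell'}^c$. If $|G|\le1$ and $G$ depends only on the path at times where $h=0$, then
\begin{equation}\label{shell}
\left|\la e^{ik\cdot X_0}G\ra\right|\le\phi(\ell,k)\left(\frac{I}{I+|k|^2}\right)^{1/2}.
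\end{equation}
\item[(c)] If $h$ vanishes off $J_a$, where $a\le L/4$, and $J_a$ is decoupled from $J_{L/2}^c$, then $I\le M(L)\int h'^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Cameron-Martin formula, for any bounded measurable $Y$,
\[
\la Y(X+\lambda h\nu)\ra=\left\la Y\exp\left(\lambda\int h'\,\nu\cdot dX-\frac{\lambda^2}{2}\int h'^2+\cA(X-\lambda h\nu)-\cA(X)\right)\right\ra .
\]
Since $b<\infty$, the action has bounded first and second derivatives $\partial\cA$ and $\partial^2\cA$ in the direction $h\nu$. Put $S=\int h'\,\nu\cdot dX-\partial\cA$. Differentiating once, and then twice with $Y=1$, we find
\begin{equation}\label{ibp}
\frac{d}{d\lambda}\Big|_{\lambda=0}\la Y(X+\lambda h\nu)\ra=\la YS\ra,\qquad\la S^2\ra=\int h'^2-\la\partial^2\cA\ra=I .
\end{equation}
Applying the first identity to the shifts of $Y$ and using Cauchy-Schwarz proves (a).

For (b), suppose that $|Y|\le1$ and $Y(X+\lambda h\nu)=e^{i|k|\lambda}Y(X)$. After multiplying $Y$ by a phase, $m=\la Y\ra$ is non-negative. Then \eqref{ibp}, applied to $\operatorname{Im}Y$, gives
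\[
|k|m=\la S\operatorname{Im}Y\ra\le\sqrt I\left(1-\la(\operatorname{Re}Y)^2\ra\right)^{1/2}\le\sqrt{I(1-m^2)},
\]
that is, $m^2\le I/(I+|k|^2)$. The first claim is the case $Y=e^{ik\cdot X_0}$. For the second, let $\Psi(X)$ be $\la e^{ik\cdot X_0}\ra_{J_\ell}$ with boundary path $X$. Then $|\Psi|\le\phi(\ell,k)$ and $\la e^{ik\cdot X_0}G\ra=\la\Psi G\ra$. By the decoupling, $\Psi$ depends only on the path in $J_{\ell'}$, which the shift translates rigidly. So the shift multiplies $\Psi$ by $e^{i|k|\lambda}$ and leaves $G$ unchanged, and we may take $Y=\Psi G/\phi(\ell,k)$.

In (c), every pair contributing to \eqref{I} has one time in $J_a$, and hence both in $J_{L/2}$. For such a pair $r=t-s\le L$, and the intervals of radius $\theta r$ about $s$ and $t$ lie in $J_L$. The first bound in \eqref{two} therefore applies with $\ell=\theta r$. The claim follows from
\begin{equation}\label{diff}
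\int(h(s+r)-h(s))^2\,ds\le r^2\int h'^2
\end{equation}
and the definition of $M(L)$.
\end{proof}

\begin{remark}
By \eqref{ibp}, $I$ is the Fisher information of the shift. For a real random variable, the first inequality in (b) appears in \cite{Zh}.
\end{remark}

The next lemma is the heart of the proof. For $m>0$ let
\begin{equation}
\Xi(m)=\int\!\!\int_0^1\phi\left(mx/|k|^2,k\right)^2dx\,\mu(dk),
\end{equation}
a non-increasing function of $m$.

\begin{lemma}[Absorption Lemma]
There is an absolute constant $C_0$ with the following property. If
\begin{equation}\label{crit}
M_0\ge2\qquad\text{and}\qquad\Xi(M_0)\le\left(2C_0\alpha^9\right)^{-1},
\end{equation}
then $M(\Lambda)\le M_0$ for all $\Lambda$, and for all $k\ne0$,
\begin{equation}\label{L2}
\int_0^\infty\phi(L,k)^2\,dL\le C\alpha^7M_0/|k|^2 .
\end{equation}
\end{lemma}
\begin{proof}
Fix $\Lambda$ and $k\ne0$, and abbreviate $M=M(\Lambda)$ and $\phi=\phi(\cdot,k)$. Set
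\[
\eta=(576e^4)^{-2}\alpha^{-3},\qquad\rho_k=\frac{M}{\eta^2|k|^2},\qquad f(\rho)=\phi(\rho)1_{\{\rho<\rho_k\}}+18e^2\alpha\eta\,\bar\phi(\eta\rho).
\]
The function $f$ is non-increasing. We claim that
\begin{equation}\label{claim}
\phi(L)\le e^2\bar f(\theta^2L),\qquad0<L\le\Lambda .
\end{equation}

Take any admissible action and boundary path, and decouple $J_{\theta^2L}$ from $J_{L/2}^c$. By \eqref{nested}, the cost is at most $1$, and the distances of the inner endpoints from $0$ have intensity at most $1/(\theta^2L)$. Let $\rho$ be the smallest of these distances, or $\theta^2L$ if $\xi$ is empty. Then $\mathbf P(\rho\le x)\le x/(\theta^2L)$, so $\mathbf Ef(\rho)\le\bar f(\theta^2L)$. By \eqref{rem1}, the claim will follow if we show that, for fixed $\xi$,
\begin{equation}\label{claim2}
\left|\la e^{ik\cdot X_0}G_\xi\ra'_{J_L}\right|\le f(\rho).
\end{equation}
As $G_\xi$ depends only on the path off $J_\rho$, the left side is at most $\phi(\rho)$. This settles the case $\rho<\rho_k$.

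If $\rho\ge\rho_k$, we make a second removal, decoupling $J_{\eta\rho}$ from $J_{\rho/2}^c$. Call the new Poisson process $\xi'$ and the new expectation $\la\cdot\ra''_{J_L}$. By \eqref{nested} the cost is at most $16\alpha\eta\le1$, so the left side of \eqref{claim2} is at most
\[
e^2\,\mathbf E\left|\la e^{ik\cdot X_0}G_\xi G_{\xi'}\ra''_{J_L}\right|,
\]
where only $\xi'$ is averaged. If $\xi'\ne\emptyset$, the modulus is at most $\phi(|u|)$, with $u$ the inner endpoint nearest to $0$. Summing over all inner endpoints and using \eqref{nested}, we see that these configurations contribute to the average at most
\[
\frac{16\alpha}{\rho}\int_0^{\eta\rho}\phi=16\alpha\eta\,\bar\phi(\eta\rho).
\]
If $\xi'=\emptyset$, let $h$ equal $1$ on $J_{\rho/2}$, vanish off $J_\rho$, and be linear in between. Part (c) of the Shift Lemma applies because of the first removal, and it gives $I\le4M/\rho\le4\eta^2|k|^2$. Inequality \eqref{shell} applies because of the second, and it bounds the modulus by $2\eta\,\phi(\eta\rho)\le2\eta\,\bar\phi(\eta\rho)$. Adding the two contributions proves \eqref{claim2}, and hence \eqref{claim}.

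Now take norms in $L^2(0,\Lambda)$ and apply \eqref{hardy} twice:
\[
\|\phi\|\le8e^2\sqrt\alpha\,\|f\|\le8e^2\sqrt\alpha\,\|\phi1_{(0,\rho_k)}\|+288e^4\alpha^{3/2}\sqrt\eta\,\|\phi\| .
\]
The last coefficient is $1/2$, and $\|\phi\|$ is finite. Since $\rho_k\ge M/|k|^2$ and $\phi$ is non-increasing, we get
\begin{equation}\label{abs}
\int_0^\Lambda\phi^2\le C\alpha\int_0^{\rho_k}\phi^2\le\frac{C\alpha^7M}{|k|^2}\int_0^1\phi\left(Mx/|k|^2\right)^2dx .
\end{equation}
Inserting this in \eqref{M}, with one more use of \eqref{hardy}, we arrive at
\[
M\le1+C_0\alpha^9M\,\Xi(M).
\]
If $M>M_0$, then \eqref{crit} gives $M\le1+M/2$, so $M\le2$, a contradiction. Thus $M\le M_0$, and \eqref{L2} follows from \eqref{abs} as $\Lambda\to\infty$.
\end{proof}

Given any $M_0$ satisfying \eqref{crit}, we take
\begin{equation}\label{A}
A=C_1\alpha^8M_0,
\end{equation}
with $C_1$ a sufficiently large absolute constant.

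\subsection{Proofs of the theorems}

\subsubsection{Proof of Theorem \ref{T1}}
We first verify \eqref{crit}. For $\ell,z>0$, let $h_{\ell,z}(t)$ equal $1$ for $|t|\le\ell$, equal $1-z^{-1}\ln(|t|/\ell)$ for $\ell\le|t|\le\ell e^z$, and vanish otherwise. Then
\begin{equation}\label{logbump}
\int(h_{\ell,z}')^2\le\frac{2}{\ell z^2},\qquad\iint_{s<t}\frac{(h_{\ell,z}(t)-h_{\ell,z}(s))^2}{(t-s)^2}\,ds\,dt\le\frac{\pi^2}{z}.
\end{equation}
The first bound is immediate. By Plancherel's theorem, the double integral is $\pi$ times the Dirichlet integral of the harmonic extension of $h_{\ell,z}$ to the upper half-plane. The harmonic extension minimizes the Dirichlet integral, and the radial extension has Dirichlet integral $\pi/z$. This proves the second bound.

Take $h=h_{1,\ln L}$ in part (b) of the Shift Lemma, and bound the cosine in \eqref{I} by $1$. For $L>1$ this gives
\begin{equation}\label{MW}
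|k|^2\phi(L,k)^2\le\frac{2}{(\ln L)^2}+\frac{\pi^2\alpha b}{\ln L}.
\end{equation}
In the definition of $\Xi$, separate the regions $x<\delta$, $|k|>1/\delta$ and $|k|<u$. For any $\delta,u\in(0,1)$ we obtain
\begin{equation}\label{Xi}
\Xi(m)\le\delta+b\delta^2+\mu(|k|<u)+u^{-2}\int|k|^2\phi(\delta^3m,k)^2\,\mu(dk).
\end{equation}
Choose $\delta$ and $u$ small, and then $M_0$ large. By \eqref{MW}, condition \eqref{crit} holds, and these choices can be made simultaneously for all $\mu$ in a uniform family.

Since only increments are involved, we may let the Brownian motion in $E_T$ start at time $-T$ and run forever. Conditioning on the path off $B=(-T/2,3T/2)$ then gives $\la\cdot\ra_B$. With $r=t-s$, the Two-Point Lemma, Cauchy-Schwarz and \eqref{L2} yield
\[
\left|E_T\left[e^{ik\cdot(X_t-X_s)}\right]\right|\le15\,\bar\phi(\theta r,k)^2\le\frac{15}{\theta r}\int_0^\infty\phi(L,k)^2\,dL\le\frac{A}{|k|^2r}.
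\]
For the second inequality in \eqref{main}, take $k=(2A/r)^{1/2}\nu$ and use $\cos x\ge1-x^2/2$.\qed

\subsubsection{Proof of Theorem \ref{T2}}
We begin with two consequences of positivity. If an admissible action has $c\ge0$, then expanding $e^{\cA}$ exhibits it as a mixture, with non-negative weights, of exponentials $\exp(i\int g\cdot dX)$ with $g$ a real step function. Each of these has positive Wiener expectation, and this remains so after multiplication by $e^{ik\cdot(X_t-X_s)}$. Multiplication by $e^{p\cdot(X_t-X_s)}$ changes the modulus of the expectation by the factor $e^{|p|^2(t-s)/2}$. The weighted Wiener expectation $E_{\cA}$ therefore satisfies
\begin{equation}\label{gauss}
E_{\cA}\left[\cos(k\cdot(X_t-X_s))\right]\ge0,\qquad E_{\cA}\left[e^{p\cdot(X_t-X_s)}\right]\le e^{|p|^2(t-s)/2}.
\end{equation}

By section A.1, a ground state exists if and only if $\lim_{T\to\infty}Z_T^2/Z_{2T}>0$, and it is then unique and not orthogonal to $\Omega$. Let $U$ be the part of $\cA_{2T}$ coming from the pairs $s<T<t$. By independence of increments and Jensen's inequality,
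\[
Z_T^2/Z_{2T}=E_{2T}\left[e^{-U}\right]\ge\exp\left(-E_{2T}[U]\right).
\]
Theorem \ref{T1} gives
\[
E_{2T}[U]\le\int\!\!\int_0^\infty r\,\min\left(\sup|w|,\frac{\alpha}{r^2}\right)\min\left(1,\frac{A}{|k|^2r}\right)dr\,\mu(dk).
\]
The inner integral is at most a constant times $1+\ln^+(1/|k|)$. Under \eqref{log} the right side is thus finite, and the ground state exists.

For the converse, let $\cA'=\cA_{2T}-U$. Jensen's inequality now gives $Z_{2T}/Z_T^2\ge\exp(E_{\cA'}[U])$. By \eqref{gauss}, $E_{\cA'}[\cos(k\cdot(X_t-X_s))]$ is non-negative, and it is at least $1-|k|^2(t-s)/2$. If $w\ge c_0t^{-2}$ for $t\ge1$, it follows that
\[
E_{\cA'}[U]\ge\frac{c_0}{2}\int_{|k|<1}\ln\min\left(T,|k|^{-2}\right)\mu(dk),\qquad T\ge1 .
\]
This diverges with $T$ when \eqref{log} fails.

We turn to the invariance principle. Section A.2 shows that, once $\psi$ exists, there is a matrix $0\le D\le1$ such that
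\begin{equation}\label{semi}
\exp\left(-tT\left[H(p/\sqrt T)-\cE(0)\right]\right)\longrightarrow e^{-t\,p\cdot Dp/2}\,(\psi,\cdot)\,\psi
\end{equation}
strongly as $T\to\infty$, for all $t>0$ and $p\in\R^d$. Insert this in the Feynman-Kac formula \eqref{FK} and divide by $e^{T\cE(0)}Z_T$, which tends to $|(\Omega,\psi)|^2>0$. We find that the finite-dimensional distributions converge to those of Brownian motion with covariance $D$. The second bound in \eqref{gauss} gives tightness, by Kolmogorov's criterion, and also convergence of second moments. Hence $D\ge(2A)^{-1}$ by \eqref{main}.\qed

\subsubsection{Proof of Theorem \ref{T3}}
By section A.1, $\cE(P)\ge\cE(0)$, so $\cE_R(0)=\cE(0)$. The upper bound follows from $H(P)+H(-P)=2H(0)+P^2$ and $\cE(P)=\cE(-P)$. For the lower bound, let $P=(n-\Phi)/R$ with $\Phi\ne0$, and put $q=|\Phi|/R$. By \eqref{FK} and \eqref{energy}, we must show that $|E_T[e^{iPX_T}]|$ decays exponentially in $T$, at rate at least $q^2/2A$.

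Admissible actions and the functionals $G_\xi$ now depend only on the path modulo $2\pi R$, which we call the circle path. Let $[\,\cdot\,]_B$ be defined like $\la\cdot\ra_B$, but with Brownian bridges on the circle. For an interval $B$, let $\Delta_B$ be the increment over $B$ of a continuous lift of the circle path. Conditioning on $\Delta_B$ shows that $[\,\cdot\,]_B$ is a mixture of expectations $\la\cdot\ra_B$. Set
\[
\delta=(1000\alpha)^{-1},\qquad L=32\pi^2M_0/(\delta q)^2 .
\]
We first prove that, for every admissible action and boundary path,
\begin{equation}\label{block}
\left|\left[\exp(iP\Delta_{J_L})\right]_{J_L}\right|\le1/2 .
\end{equation}

Let $B_+=(\delta L,\delta L+\delta^2L)$ and $B_-=-B_+$. Decouple $J_{2\delta L}$ from $J_{L/2}^c$, and $B_+$ from $B_-$. The total cost is at most $33\alpha\delta$, so by \eqref{rem2} the expectation changes by less than $1/4$. We work with the new action. Given the circle path off $B_-\cup B_+$, the pieces in $B_-$ and $B_+$ are independent, and $\Delta_{J_L}-\Delta_{B_-}-\Delta_{B_+}$ is determined. Thus the new expectation has modulus at most $[\,|\Psi|\,]_{J_L}$, where $\Psi=[\exp(iP\Delta_{B_-})]_{B_-}$ depends only on the circle path off $B_-\cup B_+$. Moreover,
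\[
[\,|\Psi|\,]_{J_L}=[Y]_{J_L},\qquad Y=\exp(iP\Delta_{B_-})\,\Psi^*/|\Psi|,
\]
where the star is complex conjugation and $Y=0$ if $\Psi=0$.

Let $h$ rise linearly from $0$ to $1$ on $B_-$, fall linearly back to $0$ on $B_+$, and be constant elsewhere. Since $2\pi Rq\le\pi$, there is $\lambda\in2\pi R\Z$ with $\pi/2\le q\lambda\le\pi$, and then $|e^{iP\lambda}-1|\ge1$. The shift by $\lambda h$ does not change the circle path off $B_-\cup B_+$, so it multiplies $Y$ by $e^{iP\lambda}$. Parts (a) and (c) of the Shift Lemma give
\[
|\la Y\ra_{J_L}|\le\lambda\sqrt I\le\frac{\pi}{q}\left(\frac{2M_0}{\delta^2L}\right)^{1/2}=\frac14
\]
for each expectation in the mixture. This proves \eqref{block}.

We now multiply these bounds over well-separated intervals, as in proofs of local limit theorems for Gibbs fields \cite{DT}. Let $N=30\sqrt\alpha$ and $m=\lfloor T/NL\rfloor$, and consider the translates of $J_L$ centered at $(j-\frac12)NL$, $1\le j\le m$. Decoupling all of them from one another costs
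\[
\eps\le m\sum_{j\ge1}\frac{4\alpha L^2}{(jNL/2)^2}\le0.03\,m .
\]
Apply \eqref{rem1} to $E_T$ and condition on the circle path off these intervals. They are then independent. At most $2|\xi|$ of them contain an endpoint of a pair in $\xi$, and by \eqref{block} each of the others contributes a factor of modulus at most $1/2$. Therefore
\[
\left|E_T\left[e^{iPX_T}\right]\right|\le e^{2\eps}\,2^{-m}\,\mathbf E\left[4^{|\xi|}\right]=2^{-m}e^{5\eps}\le e^{-m/2}.
\]
The rate of decay is at least $1/(2NL)=q^2/(C\alpha^{5/2}M_0)$, which is at least $q^2/2A$ by \eqref{A}.\qed

\subsubsection{Proof of Theorem \ref{T4}}
We improve \eqref{MW} by applying \eqref{shell} on a sequence of scales. Fix $\kappa>\pi^2/d_*$ and let $\alpha$ be large. Implied constants may depend on $\mu$ and $\kappa$. Set
\[
\delta=e^{-\alpha^{1/3}},\qquad\beta=\pi^2\sqrt\alpha,\qquad n=\lceil\kappa\sqrt\alpha\,\rceil,\qquad L_j=\left(\delta^{-3}e^{\sqrt\alpha}\right)^j .
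\]
Starting from $\Pi_0=1$, define recursively
\[
a_j=\frac1{d_*}\int|k|^2\,\Pi_j(k)\,\mu(dk),\qquad I_j=\beta\left(a_j+\delta^{1/2}\right),\qquad\Pi_{j+1}(k)=\Pi_j(k)\,\frac{I_j}{I_j+|k|^2}.
\]
Since $\Pi_j$ is radial, $\int(k\cdot\nu)^2\Pi_j\,d\mu\le a_j$ for every unit vector $\nu$. We claim that
\begin{equation}\label{ind}
\phi(L_j,k)\le\Pi_j(k)^{1/2}+168j\alpha\delta,\qquad0\le j\le n .
\end{equation}

This is clear for $j=0$. Assume it for some $j<n$, and let $L=L_{j+1}$ and $\ell'=\delta^{-2}L_j$. The function $h=h_{\ell',\sqrt\alpha}$ vanishes off $J_{\delta L}$. Decouple $J_{L_j}$ from $J_{\ell'}^c$, and $J_{\delta L}$ from $J_{L/2}^c$. The total cost is at most $24\alpha\delta$, so $\la e^{ik\cdot X_0}\ra_{J_L}$ changes by at most $168\alpha\delta$.

We estimate \eqref{I} for the new action. By \eqref{diff} and \eqref{logbump}, the first term and the pairs with $t-s\le L_j/\delta$ contribute at most $(1+\alpha bL_j/\delta)\int h'^2=O(\delta)$. The other contributing pairs lie in $J_{L/2}$, and the second bound in \eqref{two} applies to them with $\ell=L_j$. By the induction hypothesis, it bounds the expectation of the cosine in modulus by $\Pi_j+O(\alpha^{3/2}\delta)$. Using \eqref{logbump} again,
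\[
I\le\beta\left(a_j+O(\alpha^{3/2}\delta)\right)+O(\delta)\le I_j .
\]
Now \eqref{shell} gives \eqref{ind} for $j+1$.

Next we show that $a_n\le\delta^{1/4}$. The recursion reads $\Pi_j-\Pi_{j+1}=|k|^2\Pi_{j+1}/I_j$. Integrating against $\mu$ and summing over $j$, we get
\[
1\ge\frac{d_*}{\beta}\sum_{j=0}^{n-1}\frac{a_{j+1}}{a_j+\delta^{1/2}}.
\]
The $a_j$ decrease, and $a_0\le b$. If $a_n>\delta^{1/4}$, the arithmetic-geometric mean inequality bounds the right side from below by
\[
\frac{d_*n}{\beta(1+\delta^{1/4})}\left(\frac{\delta^{1/4}}{b}\right)^{1/n}.
\]
This tends to $d_*\kappa/\pi^2>1$ as $\alpha\to\infty$, a contradiction.

Together with \eqref{ind}, this gives $\int|k|^2\phi(L_n,k)^2\,d\mu=O(\delta^{1/4})$. Take $M_0=\delta^{-3}L_n$ and $u=\delta^{1/16}$ in \eqref{Xi}. Then $\Xi(M_0)=O(\delta^{\sigma/16}+\delta^{1/8})$, so \eqref{crit} holds for large $\alpha$. By \eqref{A}, $\ln A=\kappa\alpha+O(\alpha^{5/6})$. Since $\kappa>\pi^2/d_*$ was arbitrary, the theorem follows.\qed

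\subsection{Remarks on the scope of the method}
The exponent $2$ enters through the scale invariance of $(t-s)^{-2}ds\,dt$, which makes the cost of each removal independent of $L$. For slower decay the cost grows with $L$ and the argument gives nothing.

Hypothesis \eqref{W} asks for more than $|W|\le\alpha/t^2$: one measure $\mu$ must dominate the momentum transfers at all times. It fails for forward scattering in a one-dimensional Fermi gas, where the relevant momenta shrink as $1/t$. In that case the quasi-particle weight is predicted to vanish \cite{RK}. Also, our baths are Bose fields. Sections 3.2 and 3.3 concern the effective actions used in the literature cited there, and not the underlying many-fermion Hamiltonians.

Finally, Theorem \ref{T4} is an upper bound on the effective mass. We expect the constant $\pi^2/d$ to be attained by \eqref{model} with radial $F$, but we have not proved a matching lower bound.

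\appendix
\setcounter{section}{1}
\setcounter{equation}{0}
\section*{Appendix}

\subsection{The Feynman-Kac formula and positivity}
The facts in this section are standard for polaron models \cite{Fr,LMS}; we indicate why they hold for a general bath. For $0=t_0<\dots<t_n=T$,
\begin{equation}\label{FK}
\left(\Omega,e^{-(t_1-t_0)H(P_1)}\cdots e^{-(t_n-t_{n-1})H(P_n)}\Omega\right)=Z_T\,E_T\left[\exp\left(i\sum_jP_j\cdot(X_{t_j}-X_{t_{j-1}})\right)\right].
\end{equation}
Indeed, since $\varrho$ is finite, the Dyson series in $a(1)+a^\dagger(1)$ converges on vectors with finitely many bosons. Let $P(u)=P_j$ for $t_{j-1}<u<t_j$. Wick's theorem on the left, and expansion of $e^{\cA_T}$ on the right, give the same series
\[
\sum_{m\ge0}\frac1{m!}\int\exp\left(-\frac12\int_0^T\Big|P(u)-\sum_{l=1}^mk_l1_{[s_l,s_l']}(u)\Big|^2du\right)\prod_{l=1}^mw(k_l,s_l'-s_l)\,\mu(dk_l)\,ds_l\,ds_l',
\]
where $0<s_l<s_l'<T$.

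Regard a Fock vector as a sequence of functions. Every term of the Dyson series of $e^{-tH(P)}$ preserves pointwise positivity, and $e^{-tH(P)}\Omega$ is strictly positive almost everywhere in each sector. For non-negative $f,g\ne0$ we then have
\[
(f,e^{-2tH(P)}g)\ge(f,e^{-tH(P)}\Omega)\,(\Omega,e^{-tH(P)}g)>0 .
\]
By the Perron-Frobenius theorem, a ground state, if there is one, is unique and strictly positive, and so it overlaps $\Omega$. The vectors bounded pointwise in modulus by a multiple of $e^{-H(P)}\Omega$ are dense. Hence the spectral measure of $\Omega$ reaches the bottom of the spectrum:
\begin{equation}\label{energy}
\cE(P)=-\lim_{T\to\infty}\frac1T\ln\left(\Omega,e^{-TH(P)}\Omega\right).
\end{equation}
In particular $\cE(P)\ge\cE(0)$, by \eqref{FK}.

Let $\mathfrak m$ be the spectral measure of $H(0)$ in $\Omega$, so that $Z_T$ is its Laplace transform, and write $\cE=\cE(0)$. Then $Z_T^2/Z_{2T}\to\mathfrak m(\{\cE\})$. If there is an atom at $\cE$, this follows from dominated convergence. If not, Cauchy-Schwarz gives
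\[
Z_T\le\mathfrak m([\cE,\cE+\eps])^{1/2}Z_{2T}^{1/2}+e^{-(\cE+\eps)T}.
\]
The last term is $o(Z_{2T}^{1/2})$ by \eqref{energy}, and we let $\eps\to0$.

\subsection{The small-momentum limit of the semigroup}
We prove \eqref{semi} by a resolvent argument in the manner of Kipnis and Varadhan \cite{KV}; see also \cite{BS}. No spectral gap is required. Fix $p$, and put $K=H(0)-\cE(0)$, $Q=p\cdot P_f$, and
\[
K_\eps=\eps^{-2}\left[H(\eps p)-\cE(0)\right]=\eps^{-2}K-\eps^{-1}Q+|p|^2/2 .
\]
The kernel of $K$ is spanned by the unit vector $\psi$. By section A.1, $K_\eps\ge0$ for all real $\eps\ne0$. This has three consequences. First, $K_{2\eps}\ge0$ gives
\begin{equation}\label{apriori}
\eps^{-2}K\le2K_\eps+|p|^2 .
\end{equation}
Second, $(\psi,Q\psi)=0$. Third, taking the expectation of $K_\eps$ in $\psi+\eps v$ and letting $\eps\to0$,
\[
(v,Kv)-2\operatorname{Re}(v,Q\psi)+|p|^2/2\ge0,\qquad v\in D(K).
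\]
Scaling $v$ shows that $|(v,Q\psi)|^2\le\frac12|p|^2\|K^{1/2}v\|^2$. As $K^{1/2}D(K)$ is dense in $\psi^\perp$, there is a unique $\zeta\perp\psi$, linear in $p$, with
\[
(v,Q\psi)=(K^{1/2}v,\zeta)\quad\text{for }v\in D(K),\qquad\|\zeta\|^2\le|p|^2/2 .
\]
Define $D$ by $p\cdot Dp=|p|^2-2\|\zeta\|^2$, so that $0\le D\le1$.

Fix $\lambda>0$ and a vector $f$. Let $u_\eps=(\lambda+K_\eps)^{-1}f$ and $z_\eps=\eps^{-1}K^{1/2}u_\eps$. Both are bounded as $\eps\to0$, the latter by \eqref{apriori}. Let $(u,z)$ be a weak limit point. Then $K^{1/2}u=0$, so $u=\gamma\psi$ for some number $\gamma$, and $z\perp\psi$. Pair the equation $(\lambda+K_\eps)u_\eps=f$ with $\eps v$, where $v\in D(K)$, and pass to the limit. This gives
\[
(K^{1/2}v,z)=(Qv,u)=\gamma\,(K^{1/2}v,\zeta),
\]
so $z=\gamma\zeta$. Pairing it with $\psi$ instead gives
\[
(\lambda+|p|^2/2)(\psi,u_\eps)-(\zeta,z_\eps)=(\psi,f),
\]
and in the limit $\gamma=(\psi,f)/(\lambda+p\cdot Dp/2)$.

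Thus the Stieltjes transform of the spectral measure of $K_\eps$ in $f$ converges, for every $\lambda>0$, to that of a point mass of weight $|(\psi,f)|^2$ at $p\cdot Dp/2$. The measures therefore converge vaguely on $[0,\infty)$. By polarization, $e^{-tK_\eps}$ converges weakly to $e^{-t\,p\cdot Dp/2}(\psi,\cdot)\psi$ for every $t>0$. The same statement at time $2t$ shows that $\|e^{-tK_\eps}f\|$ converges to the norm of the limit, so the convergence is strong. Taking $\eps=T^{-1/2}$ gives \eqref{semi}.

\end{document}
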